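\documentclass{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\Zpb}{\overline{\mathbb Z}_p}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\gM}{\mathfrak M}
\newcommand{\rb}{\overline\rho}
\newcommand{\lb}{\overline\lambda}
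\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\type}{type}

\begin{document}

\title{Reductions of semi-stable representations and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which semisimple mod $p$ representations of the Galois group of a $p$-adic field lift to semi-stable representations with prescribed Hodge--Tate weights. The weights have to satisfy a regularity condition: over an unramified field, no two of them are equal or consecutive. The field, the size of the weights and the dimension $n$ are otherwise arbitrary, with $p\nmid 2n$, and there is no genericity hypothesis. The only obstruction is a Mazur-type inequality on inertial weights. An irreducible representation satisfying this inequality even has a lift with maximal monodromy. As applications, we prove the converse of the Bhatt--Gee--Kisin theorem for $p$ times any such weight, and we determine in which of these weights a polarized mod $p$ representation is automorphic of Iwahori level.
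\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem in integral $p$-adic Hodge theory is to list the mod $p$ reductions of Galois representations with given Hodge--Tate weights. For \emph{crystalline} representations of an unramified field there is now a strong necessary condition. By results of Gee--Kisin and Bhatt--Gee--Kisin, for which Gao--Liu \cite{GL} give proofs through integral Sen theory, the Hodge numbers of the mod $p$ Breuil--Kisin module are congruent to the Hodge--Tate weights, and its Frobenius matrix has a special shape. In \cite{BGK} this is refined to a linkage condition on inertial weights. That condition is not sufficient in general.

The filtered Sen operator of \cite{GL} exists for \emph{semi-stable} representations over any $p$-adic field. In the semi-stable setting, however, it is nilpotent modulo $p$, and the eigenvalue argument gives no congruence. This leaves open whether some other constraint takes its place.

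In this paper we solve the semi-stable problem for semisimple reductions and all \emph{strongly regular} weights: there is no constraint beyond the one already visible on the underlying $\varphi$-module. We state the classification in \S\ref{ss:main} and its applications in \S\ref{ss:app}. Remark \ref{rem:history} discusses earlier work, and Remark \ref{rem:limits} lists what we do not prove.

\subsection{Semi-stable lifts}\label{ss:main}

\begin{notation}\label{nota:intro}
Fix $n\ge2$ and a finite extension $K/\Qp$, with residue field $k=\F_q$ and ramification index $e$. The letters $\kappa$ and $\sigma$ denote embeddings $K\to\Qpb$ and $k\to\Fpb$, and $\kappa\mid\sigma$ means that $\kappa$ induces $\sigma$.
\begin{enumerate}
\item For two families $x,y$ of $n$ integers, write $x\preceq y$ if they have the same sum and, for each $r$, the sum of any $r$ entries of $x$ is at most the sum of the $r$ largest entries of $y$. For collections indexed by $\sigma$, the relation $\preceq$ is imposed at each $\sigma$. Put $\eta=(n-1,\dots,1,0)$.

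\item A \emph{Hodge type} is a collection $\lambda=(\lambda_\kappa)$ of non-increasing vectors in $\Z^n$. Put
\[
\lb_\sigma=\sum_{\kappa\mid\sigma}\lambda_\kappa,\qquad b_\sigma=\lb_\sigma-e\eta .
\]
Call $\lambda$ \emph{regular} if each $\lambda_\kappa$ is strictly decreasing, and \emph{strongly regular} if in addition each $b_\sigma$ is strictly decreasing. For $K$ unramified, strong regularity says that consecutive weights differ by at least $2$.

\item Let $A=\prod_i k_i$ be a product of finite extensions of $k$, of degrees $n_i$ with $\sum n_i=n$. Let $K_i/K$ be unramified with residue field $k_i$. Class field theory gives surjections $I_K=I_{K_i}\to k_i^\times$. So a character $\theta=(\theta_i)$ of $A^\times$ defines an $n$-dimensional representation of $I_K$,
\[
\tau(A,\theta)=\bigoplus_i\bigoplus_{j=0}^{n_i-1}\theta_i^{-q^j}.
\]

\item A \emph{weight} of $A$ is a family of integers $\mu=(\mu_\iota)$ indexed by the ring homomorphisms $\iota:A\to\Fpb$. It defines the character $\theta_\mu=\prod_\iota\iota^{\mu_\iota}$ of $A^\times$. Write $\mu_\sigma=(\mu_\iota)_{\iota\mid\sigma}$, a family of $n$ integers.
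\end{enumerate}
\end{notation}

For $K=\Qp$, the representations $\tau(A,\theta_\mu)$ are the representations $\tau(\mu,w)$ of \cite{BGK}, with $w\in S_n$ of cycle type $(n_i)$.

\begin{theorem}[cf.\ \S\ref{ss:proofmain}]\label{thm:main}
Suppose $p\nmid2n$. Let $\lambda$ be a strongly regular Hodge type, and let $\rb:G_K\to\GL_n(\Fpb)$ be semisimple. The following are equivalent.
\begin{enumerate}
\item $\rb$ has a semi-stable lift $G_K\to\GL_n(\Zpb)$ of Hodge type $\lambda$.
\item The \'etale $\varphi$-module of $\rb$ contains a lattice of type $\preceq\lb$, that is, the Kisin variety of $(\rb,\lb)$ is non-empty.
\item $\rb|_{I_K}\simeq\tau(A,\theta_\mu)$ for some $A$ and some weight $\mu\preceq\lb$.
\end{enumerate}
If $\rb$ is irreducible, they are also equivalent to:
\begin{enumerate}
\item[(4)] $\rb$ has a semi-stable lift of Hodge type $\lambda$ whose monodromy operator satisfies $N^{n-1}\neq0$.
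\end{enumerate}
\end{theorem}

In particular, the existence of a lift depends only on $\rb|_{I_K}$, and it is decided by a finite explicit computation. The representations in (4) are the higher-dimensional analogues of the representations $V_{k,\mathcal L}$. So the theorem also lists all irreducible reductions that occur as the $\mathcal L$-invariants vary.

\begin{proof}[Idea of proof]
The main point is to construct lifts. The only lifts of $\rb$ that are easy to write down are sums of induced characters. We choose one with the minimal regular weights $\eta$, and put the rest of $\mu$ into a tame inertial type $\theta_\nu$. A majorization lemma shows that this can be done with $\nu\preceq b$. Then $\nu$ is a weight of the algebraic representation $W_\lambda$ attached to $\lambda$.

We next trade the inertial type for Hodge--Tate weights by a congruence of automorphic forms. The usual way to do this compares Jordan--H\"older factors modulo $p$, which are not understood without genericity. We use instead the identity of Brauer characters
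\[
W_\lambda\otimes R_A(1)=\sum_\nu d_\nu\,R_A(\theta_\nu),
\]
where $R_A(\theta)$ is a signed Deligne--Lusztig character and the $d_\nu$ are weight multiplicities. Its terms are only virtual representations. But each $R_A(\theta)$ has \emph{non-negative} multiplicity in every generic representation of $\GL_n(K)$, so nothing cancels in a space of cusp forms. Finally, $R_A(1)$ detects only semi-stable parameters, and when $A$ is a field it detects only those with maximal monodromy.
\end{proof}

\begin{example}
Let $K=\Qp$, $n=2$, $p>2$ and $\lambda=(h,0)$ with $h\ge2$. In terms of fundamental characters, condition (3) says that $\rb|_{I_K}$ is one of
\[
\omega^{-(h-i)}\oplus\omega^{-i},\qquad
\omega_2^{-(h+i(p-1))}\oplus\omega_2^{-p(h+i(p-1))},\qquad 0\le i\le h/2 .
\]
Every irreducible $\rb$ on this list has a semi-stable non-crystalline lift with weights $(h,0)$, however large $h$ is.
\end{example}

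\begin{remark}\label{rem:history}
We comment on earlier work and on the sources of our tools.
\begin{enumerate}
\item (\emph{Explicit computations.}) The reductions of $V_{k,\mathcal L}$ for $k\le p+1$ are studied by Breuil--M\'ezard \cite{BM}, Guerberoff--Park \cite{GP} and Chitrao--Ghate \cite{CG}. Bergdall--Levin--Liu \cite{BLL} treat unbounded $k$ and large $\mathcal L$, and Park \cite{Par} treats dimension three with weights $(2,1,0)$. These papers compute the reduction of a given representation, which we do not do. We determine the set of all reductions.

\item (\emph{Necessary conditions.}) The implications $(1)\Rightarrow(2)\Leftrightarrow(3)$ are essentially known, and we include proofs for completeness. They are related to the comparison of Hodge and tame inertia polygons by Caruso--Savitt \cite{CS}. The passage to a monomial lattice is the semi-module argument of Chen--Nie \cite{CN}, which is also used in \cite{BGK}.

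\item (\emph{Existence of lifts.}) Le--Le Hung--Levin--Morra \cite{LLHLM} describe potentially crystalline deformation rings for sufficiently \emph{generic} tame types. This excludes the trivial type considered here. We follow Gee--Herzig--Liu--Savitt \cite{GHLS} in producing local lifts from global congruences. They obtain crystalline lifts in some Serre weight, and lifts of prescribed type when $\rb$ has a lift of extended Fontaine--Laffaille weight.

\item (\emph{Other ingredients.}) For the elliptic torus, the character identity above is closely related to the mod $p$ Jacquet--Langlands transfer of Gee--Geraghty \cite{GG} and Dotto \cite{Dot}. The case $b=\eta$ of the majorization Lemma \ref{lem:peel} appears in the work of Chiriv\`i--Kumar--Maffei \cite{CKM} on a conjecture of Kostant.
\end{enumerate}
\end{remark}

\subsection{Applications: crystalline lifts and automorphic weights}\label{ss:app}

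When $K$ is unramified we identify $\kappa$ with $\sigma$, and we define a Hodge type $\lambda^{(p)}$ by $\lambda^{(p)}_\sigma=p\lambda_{\sigma^p}$.

\begin{theorem}[cf.\ \S\ref{ss:proofcrys}]\label{thm:crys}
Suppose $K$ is unramified and $p\nmid2n$. Let $\lambda$ be strongly regular, and let $\rb$ be semisimple. Then $\rb$ has a crystalline lift of Hodge type $\lambda^{(p)}$ if and only if it has a semi-stable lift of Hodge type $\lambda$.

In particular, the necessary condition of Bhatt--Gee--Kisin is sufficient for all Hodge types whose weights are divisible by $p$ and differ pairwise by at least $2p$.
\end{theorem}

These are the weights for which the mod $p$ Sen operator has only one eigenvalue. The ``only if'' direction uses the structure theorems of \cite{GL}.

The second application is global; the terminology is fixed in Notation \ref{nota:global}. It is a version of the weight part of Serre's conjecture at Iwahori level, together with level raising at $p$.

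\begin{theorem}[cf.\ \S\ref{ss:proofmain}]\label{thm:global}
Let $\bar r:G_F\to\GL_n(\Fpb)$ be admissible. For each $v\mid p$, suppose $\bar r_v$ is semisimple, and let $\lambda_v$ be a strongly regular Hodge type for $F_{\tilde v}$. The following are equivalent.
\begin{enumerate}
\item $\bar r$ has an automorphic lift $\Pi$ of Hodge type $(\lambda_v)$ such that every $\Pi_{\tilde v}$ has a non-zero Iwahori-fixed vector.
\item Every pair $(\bar r_v,\lambda_v)$ satisfies condition (3) of Theorem \ref{thm:main}.
\end{enumerate}
In this case $\Pi$ can be chosen so that $\Pi_{\tilde v}$ is an unramified twist of the Steinberg representation whenever $\bar r_v$ is irreducible.
\end{theorem}

\begin{remark}\label{rem:limits}
We record the limits of these results.
\begin{enumerate}
\item Strong regularity cannot be replaced by regularity in Theorem \ref{thm:main}(4). For $K=\Qp$ and $\lambda=(1,0)$, some irreducible $\rb$ satisfy (3), but all semi-stable non-crystalline representations of this Hodge type are reducible.
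\item We expect $(3)\Rightarrow(1)$ to hold for every regular $\lambda$, but we prove this only under a further condition on $\mu$; cf.\ Remark \ref{rem:regular}. We do not treat $p\mid2n$ or non-semisimple $\rb$.
\item The weights in Theorem \ref{thm:crys} are not $p$-restricted. So it does not settle any case of the Serre weight conjecture of \cite{BGK}.
\end{enumerate}
\end{remark}

\subsection{Structure of the paper}
In \S\ref{sec:lattices} we prove the necessary conditions, using Breuil--Kisin modules. In \S\ref{sec:weightzero} we construct suitable lifts of Hodge type $\eta$. The positivity of Deligne--Lusztig multiplicities is proved in \S\ref{sec:DL}, and is applied to automorphic forms in \S\ref{sec:global}. The three theorems are deduced in \S\ref{sec:proofs}.

\subsection{Notations and conventions}

\begin{convention}\label{conv}
All functors are covariant, and the cyclotomic character has Hodge--Tate weight $-1$. The Artin map sends uniformizers to geometric Frobenius elements. So a crystalline character with weights $(h_\kappa)$ corresponds to $\prod_\kappa\kappa^{-h_\kappa}$ on $\cO_K^\times$. We write $[\theta]$ for the Teichm\"uller lift of a mod $p$ character $\theta$. We fix an isomorphism $\Qpb\simeq\mathbb C$, and write $\rec$ for the local Langlands correspondence.
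\end{convention}

\begin{notation}[Primitive pairs]\label{nota:primitive}
Call $(A,\theta)$ \emph{primitive} if each $\theta_i$ has $n_i$ distinct conjugates under $\Gal(k_i/k)$. In that case the factors of $A$ correspond to the orbits of $\chi\mapsto\chi^q$ on the characters in $\tau(A,\theta)$, counted with multiplicity. Hence a primitive pair is determined up to isomorphism by $\tau(A,\theta)$.

A semisimple $\rb$ is a sum of irreducible representations $\Ind_{G_{K_i}}^{G_K}\bar\chi_i$, with $K_i/K$ unramified. Put $A(\rb)=\prod k_i$ and $\theta(\rb)=(\bar\chi_i^{-1}|_{k_i^\times})_i$. This is the primitive pair with $\tau(A(\rb),\theta(\rb))\simeq\rb|_{I_K}$.
\end{notation}

\section{Lattices in \'etale $\varphi$-modules}\label{sec:lattices}

In this section we prove $(1)\Rightarrow(2)\Leftrightarrow(3)$ in Theorem \ref{thm:main}. No hypothesis on $p$ or on $\lambda$ is needed.

\begin{notation}
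Fix a uniformizer $\pi_K$ of $K$ and a compatible system of $p$-power roots of it, generating $K_\infty$. Let $\F\subset\Fpb$ be a finite coefficient field, which we enlarge freely. For an $\F$-representation $\rb$, let $D(\rb)$ be the \'etale $\varphi$-module of $\rb|_{G_{K_\infty}}$ over $k((u))\otimes_{\F_p}\F$. The functor $D$ is exact, and it takes unramified induction to restriction of scalars.

We have $D(\rb)=\bigoplus_\sigma D_\sigma$, with maps $\varphi:D_{\sigma^p}\to D_\sigma$ that are $\F$-linear and semilinear for $u\mapsto u^p$. A \emph{lattice} is a sum $L=\bigoplus L_\sigma$ of $\F[[u]]$-lattices $L_\sigma\subset D_\sigma$. Write the matrix of $\varphi:D_{\sigma^p}\to D_\sigma$ in bases of $L_{\sigma^p}$ and $L_\sigma$, and let $\type(L)_\sigma$ be the family of exponents of its elementary divisors.

Let $c_r(x)$ be the sum of the $r$ smallest entries of $x$. Then $x\preceq y$ if and only if $c_r(x)\ge c_r(y)$ for all $r$, with equality for $r=n$. Also $c_r(\type(L)_\sigma)$ is the least valuation of an $r\times r$ minor of the matrix above.
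\end{notation}

\begin{lemma}\label{lem:BK}
If $\rb$ has a semi-stable lift of Hodge type $\lambda$, then $D(\rb)$ contains a lattice of type $\preceq\lb$. If all weights are non-negative, the reduction of the Breuil--Kisin module of the lift is such a lattice.
\end{lemma}

\begin{proof}
Suppose first that the weights are non-negative. Let the lift be defined over the ring of integers $\cO$ of a sufficiently large $p$-adic field, with uniformizer $\varpi$. Its Breuil--Kisin module is $\gM=\bigoplus\gM_\sigma$, with $\gM_\sigma$ free over $\cO[[u]]$, and $\gM/\varpi\gM$ is a lattice in $D(\rb)$.

By \cite[\S1.2]{Kis}, the determinant of $\varphi:\gM_{\sigma^p}\to\gM_\sigma$ divides a power of $\prod_{\kappa\mid\sigma}(u-\kappa(\pi_K))$. Moreover, after inverting $p$, the elementary divisors at $u=\kappa(\pi_K)$ have exponents $\lambda_\kappa$. So every $r\times r$ minor is divisible in $\cO[[u]][1/p]$ by
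\[
\prod_{\kappa\mid\sigma}(u-\kappa(\pi_K))^{c_r(\lambda_\kappa)} .
\]
This is a distinguished polynomial, so the divisibility holds in $\cO[[u]]$. For $r=n$ the quotient is a unit. Now reduce modulo $\varpi$.

The general case follows by a Tate twist, which adds the same constant to $\lb$ and to the types of lattices.
\end{proof}

\begin{construction}[Induced modules]\label{cons:induced}
Let $K'/K$ be unramified with residue field $k'$. For a weight $m$ of $k'$, let $s_\iota=s_\iota(m)$ be the unique rational numbers with
\[
ps_{\iota^p}-s_\iota=m_\iota .
\]
Telescoping gives $\theta_m=\iota^{(|k'|-1)s_\iota}$ for each $\iota$. This has two consequences.
\begin{enumerate}
\item $\theta_m=\theta_{m'}$ if and only if $s_\iota(m)\equiv s_\iota(m')\pmod\Z$ for all $\iota$.
\item $(k',\theta_m)$ is primitive if and only if, for each $\sigma$, the $s_\iota$ with $\iota\mid\sigma$ are pairwise incongruent modulo $\Z$. Here we use $qs_{\iota^q}\equiv s_\iota$.
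\end{enumerate}
Let $\bar\chi$ be a character of $G_{K'}$ with $\bar\chi^{-1}|_{k'^\times}=\theta_m$. Then $D(\Ind\bar\chi)_\sigma$ has a basis $(e_\iota)_{\iota\mid\sigma}$, for each $\sigma$, such that
\begin{equation}\label{eq:monomial}
\varphi(e_{\iota^p})\in u^{m_\iota}\,\F[[u]]^\times\,e_\iota .
\end{equation}
Indeed, the Breuil--Kisin module of a crystalline lift of $\bar\chi$ gives this for one such $m$, by Convention \ref{conv}. By (1), we reach every other such $m$ on multiplying the $e_\iota$ by powers of $u$. In particular, $D(\Ind\bar\chi)$ contains a lattice of type $m$.
\end{construction}

\begin{prop}\label{prop:monomial}
Let $L\subset D(\rb)$ be a lattice, where $\rb$ need not be semisimple. Then $A(\rb^{\mathrm{ss}})$ has a weight $\mu$ with $\theta_\mu=\theta(\rb^{\mathrm{ss}})$ and $\mu\preceq\type(L)$.
\end{prop}

\begin{proof}
A Jordan--H\"older filtration of $\rb$ induces a filtration of $L$ by direct summands. In adapted bases the matrices of $\varphi$ are block triangular. Every non-zero minor of the block diagonal part is also a minor of the whole matrix, so $\type(\mathrm{gr}\,L)\preceq\type(L)$. The relation $\preceq$ is preserved by concatenation of families. Hence we may assume that $\rb=\Ind\bar\chi$ is irreducible.

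Use the basis \eqref{eq:monomial}, and define on $D_\sigma$
\[
v\Bigl(\sum_{\iota\mid\sigma}f_\iota e_\iota\Bigr)=\min_\iota\bigl(v_u(f_\iota)+s_\iota\bigr).
\]
Then $v(\varphi(x))=pv(x)$. For $\iota\mid\sigma$, let $t_\iota$ be the least element of $v(L_\sigma)\cap(s_\iota+\Z)$, and choose $y_\iota\in L_\sigma$ with $v(y_\iota)=t_\iota$. These $t_\iota$ are pairwise incongruent modulo $\Z$, so
\begin{equation}\label{eq:orth}
v\Bigl(\sum f_\iota y_\iota\Bigr)=\min_\iota\bigl(v_u(f_\iota)+t_\iota\bigr).
\end{equation}
The $y_\iota$ form a basis of $L_\sigma$. Otherwise $L_\sigma$ would contain a non-zero vector $\sum f_\iota y_\iota$ with all $f_\iota\in u^{-1}\F[u^{-1}]$, and \eqref{eq:orth} would contradict the minimality of some $t_\iota$.

Put $\mu_\iota=pt_{\iota^p}-t_\iota\in\Z$. Then $\theta_\mu=\theta_m$ by Construction \ref{cons:induced}(1). Write $\varphi(y_{\iota^p})=\sum_{\iota'}g_{\iota'\iota}\,y_{\iota'}$. This vector has valuation $pt_{\iota^p}$, which is congruent to $t_\iota$. So \eqref{eq:orth} gives
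\[
v_u(g_{\iota\iota})=\mu_\iota,\qquad v_u(g_{\iota'\iota})>pt_{\iota^p}-t_{\iota'}\quad(\iota'\ne\iota).
\]
In the principal minor on an index set $J$, the diagonal term therefore has strictly smaller valuation than every other term. So this minor has valuation $\sum_{\iota\in J}\mu_\iota$. It follows that $c_r(\mu_\sigma)\ge c_r(\type(L)_\sigma)$, with equality for $r=n$.
\end{proof}

\begin{cor}\label{cor:primitive}
\leavevmode
\begin{enumerate}
\item For every $A$ and every weight $\nu$ of $A$, there is a primitive pair $(A',\theta_{\nu'})$ with $\tau(A',\theta_{\nu'})\simeq\tau(A,\theta_\nu)$ and $\nu'\preceq\nu$.
\item Let $\rb$ be semisimple. Conditions (2) and (3) of Theorem \ref{thm:main} are both equivalent to
\begin{equation}\label{eq:M}
\theta(\rb)=\theta_\mu\ \text{ for some weight $\mu\preceq\lb$ of $A(\rb)$.}\tag{M}
\end{equation}
\end{enumerate}
\end{cor}

\begin{proof}
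(1) Choose characters $\bar\chi_i$ of $G_{K_i}$ such that $(\bar\chi_i^{-1}|_{k_i^\times})_i=\theta_\nu$. By Construction \ref{cons:induced}, the module $D(\bigoplus\Ind\bar\chi_i)$ contains a lattice of type $\nu$. Apply Proposition \ref{prop:monomial} to it.

(2) Condition \eqref{eq:M} implies (3) trivially, and it implies (2) by Construction \ref{cons:induced}. Condition (2) implies \eqref{eq:M} by Proposition \ref{prop:monomial}. Condition (3) implies \eqref{eq:M} by part (1) and the uniqueness of primitive pairs.
\end{proof}

\section{Lifts of minimal regular weight}\label{sec:weightzero}

Starting from \eqref{eq:M}, we construct a lift of $\rb$ of Hodge type $\eta$ whose inertial type is bounded by $b$. This is the only place where strong regularity is needed.

\subsection{Two majorization lemmas}

In this subsection $b\in\Z^n$ is any strictly decreasing vector, and $B_r=b_1+\dots+b_r$.

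\begin{lemma}\label{lem:peel}
If $x\preceq b+\eta$, then there is a permutation $h$ of $\eta$ with $x-h\preceq b$.
\end{lemma}

\begin{proof}
Arrange $x$ in non-increasing order, and take $h=\eta$. Let $z\in\{0,1\}^n$ have $r$ entries equal to $1$. We must show that $\langle x-\eta,z\rangle\le B_r$.

Let $z'$ be the sequence of slopes of the least concave majorant of the function $j\mapsto z_1+\dots+z_j$ on $\{0,\dots,n\}$. It is non-increasing. There is a partition of $\{1,\dots,n\}$ into intervals on each of which $z'$ is constant and equal to the average of $z$. The vectors $z'-z$ and $b+\eta-x$ have non-negative partial sums and total sum zero. Since $x$ and $z'$ are non-increasing, summation by parts gives
\[
\langle x,z\rangle\le\langle x,z'\rangle\le\langle b+\eta,z'\rangle .
\]
Let $z^+$, resp.\ $z^-$, be obtained from $z$ by moving the entries $1$ to the beginning, resp.\ the end, of each interval. The vector $b-\eta$ is non-increasing, and $\eta$ is a decreasing arithmetic progression. So, interval by interval,
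\[
\langle b-\eta,z'\rangle\le\langle b-\eta,z^+\rangle,\qquad
2\langle\eta,z'\rangle=\langle\eta,z^+\rangle+\langle\eta,z^-\rangle,\qquad
\langle\eta,z^-\rangle\le\langle\eta,z\rangle .
\]
Adding these, we get $\langle b+\eta,z'\rangle\le\langle b,z^+\rangle+\langle\eta,z\rangle\le B_r+\langle\eta,z\rangle$.
\end{proof}

\begin{lemma}\label{lem:move}
Suppose $x\preceq b$, and $x_i\le x_j$ for some $i\ne j$. Then $x+\delta_i-\delta_j\preceq b$, where $\delta_i$ denotes the $i$-th standard basis vector.
\end{lemma}

\begin{proof}
Let $J$ be a set of $r$ indices containing $i$ but not $j$. It suffices to show that $\sum_{l\in J}x_l<B_r$. Suppose equality holds. The inequalities for $J\smallsetminus\{i\}$ and $J\cup\{j\}$ then give $x_i\ge b_r>b_{r+1}\ge x_j$, a contradiction.
\end{proof}

\subsection{Splittings}

\begin{defn}
Let $\rb$ be semisimple and let $\lambda$ be regular. A \emph{$\lambda$-splitting} of $\rb$ is a tuple $(\nu,h^1,\dots,h^e)$ of weights of $A(\rb)$ such that $\nu\preceq b$, every $h^j_\sigma$ is a permutation of $\eta$, and
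\[
\theta(\rb)=\theta_{\nu+h^1+\dots+h^e}.
\]
It is \emph{elliptic} if $A(\rb)$ is a field and $(A(\rb),\theta_\nu)$ is primitive.
\end{defn}

\begin{prop}\label{prop:splitting}
Suppose $\lambda$ is strongly regular and $\rb$ satisfies \eqref{eq:M}.
\begin{enumerate}
\item $\rb$ has a $\lambda$-splitting.
\item If $\rb$ is irreducible and $p>2$, it has an elliptic $\lambda$-splitting.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $\mu_\sigma\preceq b_\sigma+e\eta$. Apply Lemma \ref{lem:peel} successively with the strictly decreasing vectors $b_\sigma+j\eta$, for $j=e-1,\dots,0$.

(2) Here $A=A(\rb)$ is the extension of $k$ of degree $n$. Take a splitting $(\nu,h^1,\dots,h^e)$, and suppose $\theta_\nu$ is fixed by some $\gamma\neq1$ in $\Gal(A/k)$. The weight $\nu^\gamma:\iota\mapsto\nu_{\iota\circ\gamma}$ defines the same character as $\nu$, and $\nu^\gamma\preceq b$. So we are free to replace $\nu$ by $\nu^\gamma$.

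Fix one $\sigma$, and order the embeddings $\iota\mid\sigma$ by the values of $h^1$. The families $\nu_\sigma$ and $\nu^\gamma_\sigma$ cannot both be strictly increasing. Indeed, they have the same entries, so they would be equal and injective, whereas $\gamma$ moves every $\iota$. After replacing $\nu$ by $\nu^\gamma$ if necessary, we can thus find $\iota,\iota'\mid\sigma$ with
\[
h^1_\iota=h^1_{\iota'}+1,\qquad\nu_\iota\le\nu_{\iota'} .
\]
Put $\alpha=\delta_\iota-\delta_{\iota'}$. Then $(h^1-\alpha)_\sigma$ is again a permutation of $\eta$, and $\nu+\alpha\preceq b$ by Lemma \ref{lem:move}. So $(\nu+\alpha,h^1-\alpha,h^2,\dots,h^e)$ is a $\lambda$-splitting. We claim that it is elliptic.

We have $\theta_\alpha=\iota^{1-q^d}$ for some $0<d<n$, and the character $\iota$ has order $q^n-1$. It suffices to find a group of characters that contains all non-primitive characters but not $\theta_\alpha$. If $n=2$, take the characters of order dividing $q-1$; the order of $\theta_\alpha$ is $q+1$. If $n\ge3$, then since $q$ is odd, Zsigmondy's theorem gives a prime $\ell$ that divides $q^n-1$ but no $q^j-1$ with $0<j<n$. Take the characters of order prime to $\ell$.
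\end{proof}

\begin{construction}\label{cons:lift}
Let $\rb=\bigoplus\Ind_{G_{K_i}}^{G_K}\bar\chi_i$ be as in Notation \ref{nota:primitive}, with a $\lambda$-splitting $(\nu,h^1,\dots,h^e)$. Number the embeddings above $\sigma$ as $\kappa_{\sigma,1},\dots,\kappa_{\sigma,e}$. The embeddings of $K_i$ correspond to the pairs $(\kappa_{\sigma,j},\iota)$ with $\iota:k_i\to\Fpb$ above $\sigma$. Choose a crystalline character $\psi_i$ of $G_{K_i}$ with weight $h^j_\iota$ at $(\kappa_{\sigma,j},\iota)$, and put
\[
\rho_0=\bigoplus_i\Ind_{G_{K_i}}^{G_K}\bigl(\psi_i\cdot[\bar\chi_i\bar\psi_i^{-1}]\bigr).
\]
This is a lift of $\rb$ with weights $\eta$ at every $\kappa$. Its inertial type, that is, the restriction to $I_K$ of its Weil--Deligne representation, is $\tau(A(\rb),[\theta_\nu])$. It becomes a sum of crystalline characters over a finite extension, so it is potentially diagonalizable in the sense of \cite[\S1.4]{BLGGT}.
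\end{construction}

\section{Positivity of Deligne--Lusztig multiplicities}\label{sec:DL}

In this section we compute the multiplicity of a Deligne--Lusztig character in a generic representation of $\GL_n(K)$. Put $G=\GL_n(k)$ and $K(1)=\ker(\GL_n(\cO_K)\to G)$.

\begin{notation}\label{nota:DL}
Let $A$ have $r$ factors. The group $A^\times$ is the group of rational points of a maximal torus $T$ of $\GL_n$ over $k$. For a character $\theta:A^\times\to\Qpb^\times$, put
\[
R_A(\theta)=(-1)^{n-r}R_T^G(\theta).
\]
Extend $R_A$ linearly to all functions on $A^\times$. Two pairs $(A,\theta)$ are geometrically conjugate exactly when they have isomorphic $\tau(A,\theta)$. We use the following standard facts.
\begin{enumerate}
\item If $f$ is a class function on $G$ that depends only on semisimple parts, then $f\cdot R_A(1)=R_A(f|_{A^\times})$; cf.\ \cite[Ch.~12]{DM}.

\item The Steinberg character is $\St=\frac1{n!}\sum_{w\in S_n}R_{A_w}(1)$, where the factors of $A_w$ have the cycle lengths of $w$ as degrees; cf.\ \cite[\S7]{DL}.

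\item Each geometric conjugacy class $x$ has an irreducible generic character $\gamma_x$ attached to it. The product $\langle R_A(\theta),\gamma_x\rangle$ equals $1$ if $(A,\theta)\in x$, and equals $0$ otherwise; cf.\ \cite[\S10]{DL}.

\item The Harish-Chandra restriction of $R_A(\theta)$ to a standard Levi subgroup $\prod_j\GL_{m_j}(k)$ is
\[
\sum\ \boxtimes_j\,R_{A_j}(\theta|_{A_j^\times}),
\]
where the sum runs over the ordered decompositions $A=\prod_jA_j$ with $\dim_kA_j=m_j$. This is the Mackey formula for a torus; cf.\ \cite[Ch.~11]{DM}.
\end{enumerate}
For an irreducible smooth representation $\pi$ of $\GL_n(K)$, define
\[
n_\pi(A,\theta)=\dim\bigl(R_A(\theta)\otimes\pi^{K(1)}\bigr)^G=\langle R_A(\theta^{-1}),\pi^{K(1)}\rangle\in\Z .
\]
\end{notation}

\begin{prop}\label{prop:positive}
Let $\pi$ be irreducible and generic, and write $\rec(\pi)=\bigoplus_j\phi_j$ as a sum of indecomposable Weil--Deligne representations. Then $n_\pi(A,\theta)$ is the number of ordered decompositions $A=\prod_jA_j$ such that
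\[
\phi_j|_{I_K}\simeq\tau(A_j,\theta|_{A_j^\times})\quad\text{for all }j .
\]
In particular:
\begin{enumerate}
\item $n_\pi(A,\theta)\ge0$ for all $(A,\theta)$.
\item If $(A,\theta)$ is primitive, and $\rec(\pi)$ has $N=0$ and inertial type $\tau(A,\theta)$, then $n_\pi(A,\theta)>0$.
\item If $n_\pi(A,1)>0$, then $I_K$ acts trivially on $\rec(\pi)$. If moreover $A$ is a field, then $N^{n-1}\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\pi$ is generic, it is the full parabolic induction of $\boxtimes_j\pi_j$, where $\pi_j$ is essentially square-integrable with $\rec(\pi_j)=\phi_j$; cf.\ \cite[Thm.~9.7]{Zel}. By the Iwasawa decomposition, $\pi^{K(1)}$ is the Harish-Chandra induction of $\boxtimes_j\pi_j^{K(1)}$.

We use the known description of the discrete series at depth zero; cf.\ \cite[\S6]{SchZ} and \cite{SilZ}. The space $\pi_j^{K(1)}$ vanishes unless $\phi_j$ is tame. If $\phi_j$ is tame, it is the irreducible generic representation $\gamma_x$, where $x$ consists of the pairs $(B,\psi^{-1})$ with $\tau(B,\psi)\simeq\phi_j|_{I_K}$. The formula now follows from Frobenius reciprocity and Notation \ref{nota:DL}(3),(4).

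Items (1) and (3) are immediate from the formula. In (2), each $\phi_j$ is a tame irreducible representation of the Weil group. So $\phi_j|_{I_K}$ is a single orbit of characters under $\chi\mapsto\chi^q$. Since $(A,\theta)$ is primitive, these orbits can be matched with the factors of $A$.
\end{proof}

\begin{notation}
For a regular Hodge type $\lambda$, let $W_\lambda$ be the $\Qpb$-representation
\[
W_\lambda=\bigotimes_\kappa V(\lambda_\kappa-\eta)\circ\kappa
\]
of $\GL_n(\cO_K)$, where $V(a)$ is the irreducible algebraic representation of highest weight $a$. For the Hodge type $\eta$ this is the trivial representation. A bar denotes the class of the reduction of a lattice in the Grothendieck ring $K_0(\Fpb[G])$.
\end{notation}

\begin{lemma}\label{lem:brauer}
Let $\lambda$ be regular.
\begin{enumerate}
\item For each $A$ there are positive integers $d_\nu$, indexed by the weights $\nu\preceq b$ of $A$, such that
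\[
\overline{W_\lambda\otimes R_A(1)}=\sum_{\nu\preceq b}d_\nu\,\overline{R_A([\theta_\nu])}.
\]
\item If $K$ is unramified, then $\overline{W_{\lambda^{(p)}}}=\overline{W_\lambda\otimes\St}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The weights of the algebraic representation $\bigotimes_{\kappa\mid\sigma}V(\lambda_\kappa-\eta)$ are exactly the integer vectors $\preceq b_\sigma$. For $a\in A^\times\subset G$, the eigenvalues of the matrix $\sigma(a)$ are the $\iota(a)$ with $\iota\mid\sigma$. So the Brauer character of $\overline{W_\lambda}$ restricts on $A^\times$ to $\sum_{\nu\preceq b}d_\nu[\theta_\nu]$, where $d_\nu>0$ is a product of weight multiplicities. Extend this Brauer character to $G$ through semisimple parts, and apply Notation \ref{nota:DL}(1).

(2) By the Weyl character formula, for $x$ strictly decreasing,
\[
\operatorname{ch}V(px-\eta)(t)=\operatorname{ch}V((p-1)\eta)(t)\cdot\operatorname{ch}V(x-\eta)(t^p).
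\]
Take $x=\lambda_{\sigma^p}$ at the embedding $\sigma$, and multiply over $\sigma$. The second factors give the Brauer character of $\overline{W_\lambda}$. The first factors give that of the Steinberg module of highest weight $(q-1)\eta$, which is $\overline{\St}$.
\end{proof}

\section{Congruences between automorphic forms}\label{sec:global}

We recall the global results that we need, and then prove the key existence statement, Theorem \ref{thm:key}. From now on $p\nmid2n$.

\subsection{Review of automorphic lifts}

\begin{notation}\label{nota:global}
Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Assume that $F/F^+$ is unramified at all finite places, that every place $v\mid p$ of $F^+$ splits in $F$, and that $\zeta_p\notin F$. For each $v\mid p$ fix a place $\tilde v\mid v$ of $F$, with residue field $k_v$.

Let $\bar r:G_F\to\GL_n(\Fpb)$ be irreducible, and put $\bar r_v=\bar r|_{G_{F_{\tilde v}}}$. An \emph{automorphic lift} of $\bar r$ is a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\Pi$ of $\GL_n(\mathbb A_F)$, unramified at the places inert over $F^+$, whose Galois representation $r_\Pi$ reduces to $\bar r$. Put $r_{\Pi,v}=r_\Pi|_{G_{F_{\tilde v}}}$. The \emph{Hodge type} of $\Pi$ is the tuple of Hodge types of the $r_{\Pi,v}$.

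Each $\Pi_{\tilde v}$ is generic, since $\Pi$ is cuspidal. By \cite{Car}, the representation $r_{\Pi,v}$ is de Rham, and
\begin{equation}\label{eq:lgc}
\mathrm{WD}(r_{\Pi,v})^{\mathrm{F\text{-}ss}}\simeq\rec\bigl(\Pi_{\tilde v}\otimes|\det|^{(1-n)/2}\bigr),
\end{equation}
compatibly with the monodromy operators.

Call $\bar r$ \emph{admissible} if $\bar r(G_{F(\zeta_p)})$ is adequate in the sense of \cite{Tho}, and $\bar r$ has an automorphic lift whose Galois representation is potentially diagonalizable at all places above $p$.
\end{notation}

\begin{theorem}\label{thm:cited}
\leavevmode
\begin{enumerate}
\item \textnormal{(\cite[Lem.~A.5, Cor.~A.7]{EG}.)} Suppose $\rb:G_K\to\GL_n(\Fpb)$ has a potentially diagonalizable lift of regular Hodge type. Then there are a field $F$ and an admissible $\bar r$ such that $F_{\tilde v}\simeq K$ and $\bar r_v\simeq\rb$ for all $v\mid p$.

\item \textnormal{(\cite[Thm.~4.4.1]{BLGGT}, in the form of \cite[Thm.~A.4.1]{BLGG}.)} Let $\bar r$ be admissible. For each $v\mid p$, let $\rho_v$ be a potentially diagonalizable lift of $\bar r_v$ of regular Hodge type. Then $\bar r$ has an automorphic lift $\Pi$ such that each $r_{\Pi,v}$ is potentially crystalline, with the same Hodge type and inertial type as $\rho_v$.
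\end{enumerate}
\end{theorem}

Put $\mathbf G=\prod_{v\mid p}\GL_n(k_v)$. For a tuple $\lambda=(\lambda_v)$ of regular Hodge types, put $W_\lambda=\boxtimes_vW_{\lambda_v}$.

\begin{prop}\label{prop:m}
Let $\Pi_0$ be an automorphic lift of $\bar r$. There are a homomorphism $m:K_0(\Fpb[\mathbf G])\to\Z$ and integers $c_\Pi\ge0$, indexed by the automorphic lifts of $\bar r$, with the following properties. First, $c_{\Pi_0}>0$. Second, for every tuple $\lambda$ of regular Hodge types and all virtual $\Qpb$-representations $X_v$ of $\GL_n(k_v)$,
\begin{equation}\label{eq:m}
m\bigl(\overline{W_\lambda\otimes\boxtimes_vX_v}\bigr)=\sum_{\Pi\text{ of Hodge type }\lambda}c_\Pi\prod_{v\mid p}\dim\bigl(X_v\otimes\Pi_{\tilde v}^{K(1)}\bigr)^{\GL_n(k_v)} .
\end{equation}
The sum has finitely many non-zero terms.
\end{prop}

\begin{proof}
This is the usual formalism of algebraic automorphic forms; cf.\ \cite[\S6]{Tho} and \cite[\S5]{EG}. As $F/F^+$ is unramified at all finite places, $[F^+:\mathbb Q]$ is even. So there is a unitary group $H/F^+$ in $n$ variables, split by $F$, which is compact at infinity and quasi-split at all finite places. Use $\tilde v$ to identify $H(F_v^+)$ with $\GL_n(F_{\tilde v})$, and put $U_p=\prod_v\GL_n(\cO_{F_{\tilde v}})$.

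By \cite{Lab}, $\Pi_0$ descends to an automorphic representation of $H$ that is unramified at the inert places. Choose a compact open subgroup $U^p$ away from $p$, hyperspecial at the inert places, which fixes a non-zero vector in this descent. Shrink it at a split place so that $U=U^pU_p$ acts freely on $H(F^+)\backslash H(\mathbb A_{F^+}^\infty)$. For a $U_p$-module $M$, put
\[
S(M)=\bigl\{f:H(F^+)\backslash H(\mathbb A^\infty_{F^+})\to M\ \bigm|\ f(gx)=x_p^{-1}f(g)\text{ for }x\in U\bigr\}.
\]
Evaluation at double coset representatives identifies $S(M)$ with a finite sum of copies of $M$. Let $\mathfrak m$ be the maximal ideal attached to $\bar r$ in the Hecke algebra at the good split places. Then $M\mapsto S(M)_{\mathfrak m}$ is exact. The kernel of $U_p\to\mathbf G$ is pro-$p$, so $m(M)=\dim_{\Fpb}S(M)_{\mathfrak m}$ defines a homomorphism on $K_0(\Fpb[\mathbf G])$.

Both sides of \eqref{eq:m} are additive in each $X_v$, so we may assume that the $X_v$ are true representations. Let $M$ be a stable lattice in $W_\lambda\otimes\boxtimes_vX_v$. By exactness, the left side is $\dim S(M)_{\mathfrak m}[1/p]$. This space is a direct sum, with multiplicities, of the spaces
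\[
(\pi^{\infty,p})^{U^p}\otimes(\boxtimes_vX_v\otimes\pi_p)^{U_p},
\]
where $\pi$ runs over the automorphic representations of $H$ that belong to $\mathfrak m$ and have $\pi_\infty$ dual to $W_\lambda$. By \cite{Lab}, each such $\pi$ has a base change $\Pi$ to $\GL_n(\mathbb A_F)$, unramified at the inert places and with $\Pi_{\tilde v}\simeq\pi_v$. It is cuspidal since $\bar r$ is irreducible, and it has Hodge type $\lambda$. Let $c_\Pi$ be the sum of $\dim(\pi^{\infty,p})^{U^p}$ over the $\pi$ with base change $\Pi$, counted with multiplicity.
\end{proof}

\subsection{From inertial types to weights}

\begin{theorem}\label{thm:key}
Let $\bar r$ be admissible, and let $\lambda=(\lambda_v)$ be a tuple of regular Hodge types. Suppose that each $\bar r_v$ is semisimple and is given a $\lambda_v$-splitting.
\begin{enumerate}
\item $\bar r$ has an automorphic lift $\Pi$ of Hodge type $\lambda$ such that every $r_{\Pi,v}$ is semi-stable, with $N^{n-1}\ne0$ at each $v$ where the splitting is elliptic.
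\item If $p$ is unramified in $F$, then $\bar r$ has an automorphic lift $\Pi'$ of Hodge type $(\lambda_v^{(p)})$ such that every $r_{\Pi',v}$ is crystalline.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:cited}(2) to the lifts of Construction \ref{cons:lift}. We get an automorphic lift $\Pi_0$ with all Hodge types equal to $\eta$, such that each $r_{\Pi_0,v}$ is potentially crystalline. By Corollary \ref{cor:primitive}(1), its inertial type can be written as
\[
\tau(A_v,[\theta_{\nu^0_v}]),\qquad\text{with $(A_v,\theta_{\nu^0_v})$ primitive and }\nu^0_v\preceq b_v .
\]
Where the splitting is elliptic, we take for $A_v$ the field $A(\bar r_v)$.

Let $m$ and $c_\Pi$ be given by Proposition \ref{prop:m} for $\Pi_0$. For a tuple of weights $\nu=(\nu_v)$ of the $A_v$, formula \eqref{eq:m} in Hodge type $\eta$ reads
\[
m\bigl(\overline{\boxtimes_vR_{A_v}([\theta_{\nu_v}])}\bigr)=\sum_{\Pi\text{ of Hodge type }\eta}c_\Pi\prod_vn_{\Pi_{\tilde v}}(A_v,[\theta_{\nu_v}]).
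\]
Every term on the right is non-negative, by Proposition \ref{prop:positive}(1). For $\nu=\nu^0$ the term of $\Pi_0$ is positive, by \eqref{eq:lgc} and Proposition \ref{prop:positive}(2). Since $\nu^0_v\preceq b_v$, Lemma \ref{lem:brauer}(1) now gives
\begin{equation}\label{eq:pos}
m\bigl(\overline{W_\lambda\otimes\boxtimes_vR_{A_v}(1)}\bigr)=\sum_{\nu_v\preceq b_v}\Bigl(\prod_vd_{\nu_v}\Bigr)\,m\bigl(\overline{\boxtimes_vR_{A_v}([\theta_{\nu_v}])}\bigr)>0 .
\end{equation}
Apply \eqref{eq:m} in Hodge type $\lambda$ to the left side. We find an automorphic lift $\Pi$ of Hodge type $\lambda$ with $n_{\Pi_{\tilde v}}(A_v,1)>0$ for all $v$. Item (1) follows from Proposition \ref{prop:positive}(3) and \eqref{eq:lgc}.

For (2), Lemma \ref{lem:brauer}(2) and Notation \ref{nota:DL}(2) show that $m(\overline{W_{\lambda^{(p)}}})$ is the average, over all $(w_v)\in\prod_vS_n$, of the integers
\[
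m\bigl(\overline{W_\lambda\otimes\boxtimes_vR_{A_{w_v}}(1)}\bigr).
\]
These are non-negative by \eqref{eq:m} and Proposition \ref{prop:positive}(1), and one of them is positive by \eqref{eq:pos}. So $m(\overline{W_{\lambda^{(p)}}})>0$. Apply \eqref{eq:m} with all $X_v$ trivial. We obtain an automorphic lift $\Pi'$ of Hodge type $\lambda^{(p)}$ with every $\Pi'_{\tilde v}$ unramified. Then $r_{\Pi',v}$ is crystalline by \eqref{eq:lgc}.
\end{proof}

\section{Classification of reductions}\label{sec:proofs}

We now combine the necessary conditions of \S\ref{sec:lattices} with Theorem \ref{thm:key}.

\subsection{The semi-stable case}\label{ss:proofmain}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:BK} gives $(1)\Rightarrow(2)$, and $(4)\Rightarrow(1)$ is trivial. By Corollary \ref{cor:primitive}, conditions (2) and (3) are both equivalent to \eqref{eq:M}.

Assume \eqref{eq:M}. By Proposition \ref{prop:splitting}, $\rb$ has a $\lambda$-splitting, which we take to be elliptic if $\rb$ is irreducible. By Construction \ref{cons:lift} and Theorem \ref{thm:cited}(1), there is an admissible $\bar r$ with $\bar r_v\simeq\rb$ for all $v\mid p$. Let $\Pi$ be given by Theorem \ref{thm:key}(1). As $\bar r$ is irreducible, any stable lattice in $r_\Pi$ reduces to $\bar r$. Its restriction to $G_{F_{\tilde v}}$ is therefore a lift of $\rb$. This lift satisfies (1), and it satisfies (4) if $\rb$ is irreducible.
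\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By \eqref{eq:lgc}, $\Pi_{\tilde v}$ has a non-zero Iwahori-fixed vector if and only if $r_{\Pi,v}$ is semi-stable. It is an unramified twist of the Steinberg representation if and only if moreover $N^{n-1}\ne0$. So $(1)\Rightarrow(2)$ follows from Lemma \ref{lem:BK} and Corollary \ref{cor:primitive}. The converse and the last assertion follow from Corollary \ref{cor:primitive}, Proposition \ref{prop:splitting} and Theorem \ref{thm:key}(1).
\end{proof}

\begin{remark}\label{rem:regular}
Let $\lambda$ be only regular, and suppose \eqref{eq:M} holds. Assume that, at each $\sigma$ where $b_\sigma$ is not strictly decreasing, the entries of $\mu_\sigma$ differ pairwise by at least $e$. Then $\rb$ still has a semi-stable lift of Hodge type $\lambda$. Indeed, at such a $\sigma$ arrange $\mu_\sigma$ in decreasing order. Then $\mu_\sigma-e\eta$ is non-increasing, hence $\preceq b_\sigma$. So a $\lambda$-splitting exists, and Theorem \ref{thm:key} applies as above.
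\end{remark}

\subsection{The crystalline case}\label{ss:proofcrys}

\begin{proof}[Proof of Theorem \ref{thm:crys}]
Suppose $\rb$ has a semi-stable lift of Hodge type $\lambda$. Then it satisfies \eqref{eq:M}. Repeat the proof of Theorem \ref{thm:main}, using Theorem \ref{thm:key}(2) in place of Theorem \ref{thm:key}(1). This gives a crystalline lift of Hodge type $\lambda^{(p)}$.

Conversely, let $T$ be a crystalline lift of Hodge type $\lambda^{(p)}$, defined over $\cO$. The mod $p$ cyclotomic character equals its own $p$-th power, so after a twist we may assume that all weights are non-negative. Regard $T$ as a $\Z_p$-representation, and let $\gM$ be its Breuil--Kisin module. All Hodge--Tate weights of $T$ are divisible by $p$. So by \cite[Thm.~1.11(2), Thm.~1.14]{GL}, a $k[[u]]$-basis $\vec e$ of $\gM/p\gM$ satisfies
\[
\varphi(\vec e)=\vec e\,X\Lambda Y .
\]
Here $X$ is invertible over $k[[u]]$, $Y$ is invertible over $k[[u^p]]$, and $\Lambda$ is diagonal with entries powers of $u^p$.

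Thus $(\Lambda Y)^{-1}=\varphi(Z)$ for an invertible matrix $Z$ over $k((u))$, and $\varphi(\vec eZ)=\vec eX$ is a basis of $\gM/p\gM$. The $k[[u]]$-span of $\vec eZ$ is therefore
\[
\{x\in(\gM/p\gM)[1/u]:\ \varphi(x)\in\gM/p\gM\}.
\]
In particular it is stable under $\cO$. Its image $L\subset D(\rb)$ is a lattice such that $\varphi(L)$ generates $\gM/\varpi\gM$. Applying $\varphi$ to bases of $L$, we get
\[
p\cdot\type(L)_{\sigma^p}=\type(\gM/\varpi\gM)_\sigma\preceq p\lambda_{\sigma^p},
\]
where the inequality is Lemma \ref{lem:BK}. So $\type(L)\preceq\lambda$, and Theorem \ref{thm:main} gives a semi-stable lift of Hodge type $\lambda$.

For the last assertion, the Hodge types in question are exactly the $\lambda^{(p)}$ with $\lambda$ strongly regular. The condition of \cite{BGK} says that $\rb|_{I_K}\simeq\tau(A,\theta_\mu)$, where the dominant rearrangement of $\mu$ satisfies $\mu\uparrow\lambda^{(p)}$. This implies that $\mu\preceq\lambda^{(p)}$ and that all $\mu_\iota$ are divisible by $p$. Define $\mu'$ by $\mu'_{\iota^p}=\mu_\iota/p$. Then $\theta_{\mu'}=\theta_\mu$ and $\mu'\preceq\lambda$. By Theorem \ref{thm:main} and the first assertion, $\rb$ has a crystalline lift of Hodge type $\lambda^{(p)}$.
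\end{proof}

\end{document}
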